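\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf\boldmath #1}}

\title{Packing a surgery link into a small cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two descriptions of a closed spin $3$-manifold: by a triangulation,
and by surgery on a link in $S^3$ with even framings. We ask how large the link
must be when the triangulation has $n$ tetrahedra.

We prove that the framed link can be drawn in the cubic lattice inside a cube of
side $O(\sqrt n)$. It then has length $O(n^{3/2})$ and a blackboard-framed
diagram with $O(n^2)$ crossings. By a theorem of Lackenby, all three bounds are
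asymptotically tight, even if the spin structure is disregarded. The same proof
yields a simply connected spin $4$-manifold with $n^{1+o(1)}$ simplices and the
given boundary, where Costantino and Thurston obtained $O(n^4)$.

The main step splits a $3$-manifold into much smaller ones with only linearly
many connections among them. It uses a random coloring and a bound of Disarlo
and Parlier on flip distances.
\end{abstract}

\section{Introduction}

Let $M$ be a closed, connected, oriented $3$-manifold. (We work in the piecewise
linear category, and triangulations are simplicial. Allowing arbitrary face
pairings would change the number of tetrahedra only by a constant factor.)

By the theorem of Lickorish and Wallace \cite{Lic,Wal}, $M$ is obtained by
surgery on a framed link in $S^3$. We regard a framed link as a union of
disjoint annuli, and we call it \emph{even} if all of its framings are even. For
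an even link, the spin structure of $S^3$ extends from the exterior of the link
to the surgered manifold, and we say that the link \emph{presents} the resulting
spin manifold. Every $M$ has a spin structure, and each of its spin structures
is presented by some even link \cite{Kap}.

The problem studied in this paper is the following: Given a triangulation of $M$
with $n$ tetrahedra and a spin structure on $M$, we want to present them by a
link that is as small as possible. A surface is called \emph{cubical} if it is a
union of unit squares of the lattice $\Z^3$. Let $f(n)$ be the least integer $r$
such that every spin $3$-manifold with at most $n$ tetrahedra is presented by a
cubical even link in $[0,r]^3$. As we will see, a bound on $f$ also bounds the
length of the link, its crossing number, and its framings.

The analogous question for graphs suggests what to expect. Kolmogorov and
Barzdin \cite{KB} showed that a graph of bounded degree with $n$ vertices can be
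built from wires of unit thickness in a cube of side $O(\sqrt n)$, and that
random graphs need this much room. Their construction cannot simply be applied
to a surgery link, because no way is known of encoding such a link by a graph
with $O(n)$ vertices and bounded local data.

The quantitative study of the Lickorish--Wallace theorem was begun by Costantino
and Thurston \cite{CT}, who asked how efficiently $3$-manifolds bound
$4$-manifolds and how surgery diagrams compare with triangulations. They
constructed a $4$-manifold with $O(n^2)$ simplices bounded by $M$ and, for
hyperbolic $M$ of volume $V$, a rational surgery diagram with $O(V^2)$
crossings. Lackenby \cite{Lac} proved that the latter bound is sharp. In the
spin case, however, the construction of \cite{CT} gives a $4$-manifold with
$O(n^4)$ simplices, and the true order of growth was left open.

\heading{The results. }
We show that a spin $3$-manifold needs no more room than a graph.

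\begin{theorem}\label{t:cube}
We have $f(n)=O(\sqrt n)$.
\end{theorem}

Throughout the paper, $O(\cdot)$ hides only absolute constants. The theorem
determines the worst-case size of even surgery links in three senses at once.

\begin{corollary}\label{c:sharp}
Every closed connected spin $3$-manifold with $n$ tetrahedra is presented by an
even link that
\begin{enumerate}
\item[\rm(i)] is cubical and lies in a cube of side $O(n^{1/2})$,
\item[\rm(ii)] has total length $O(n^{3/2})$ in the lattice, and
\item[\rm(iii)] has a diagram with $O(n^2)$ crossings in which the framing is
the blackboard framing.
\end{enumerate}
For infinitely many $n$, each of these bounds is tight up to a constant factor,
even if arbitrary rational surgery coefficients are allowed.
\end{corollary}

The proof also shows that the exponent in the spin problem of \cite{CT} is~$1$.

\begin{theorem}\label{t:fill}
Every closed connected spin $3$-manifold with at most $n$ tetrahedra, $n\ge16$,
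is the spin boundary of a simply connected spin $4$-manifold triangulated with
$n\exp(O((\log\log n)^2))$ simplices.
\end{theorem}

Both theorems are proved by induction, for \emph{pairs} consisting of a spin
$3$-manifold and a surface in it. The surface carries marked discs, called
\emph{sockets}. A pair is \emph{assembled} from other pairs if it arises from
them by connected sums at sockets followed by surgeries. The \emph{size} of a
pair $P$ is the number of tetrahedra needed to triangulate it, $\rho(P)$ is the
side of the smallest cube that holds a surgery presentation of $P$, and
$\tau(P)$ is the number of tetrahedra in the smallest triangulated ball that
holds one. The precise definitions are in Section~\ref{s:pairs}. The inductive
step consists of two propositions.

\begin{proposition}[Assembling]\label{p:assemble}
Let a connected pair $P$ be assembled from connected pairs $Z,P_1,\dots,P_m$.
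\begin{enumerate}
\item[\rm(i)] If $m\le k^3$, and each $P_i$ has $\rho(P_i)\le r$ and at most $p$
sockets, then
\[
\rho(P)=O\bigl(kr+k^{3/2}\sqrt p+\rho(Z)\bigr).
\]
\item[\rm(ii)] If $S=1+\tau(Z)+\sum_i\tau(P_i)$, then $\tau(P)=O(S\log S)$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Size reduction]\label{p:reduce}
For $N$ sufficiently large, every connected pair of size at most $N$ is
assembled from connected pairs $Z,P_1,\dots,P_m$, where $m\le N^{1/6}+1$, and
each $P_i$ has size $O(N^{5/6}\log N)$ and $O(N^{5/6})$ sockets. We can require
either $\rho(Z)=O(\sqrt N)$ or $\tau(Z)=O(N\log N)$.
\end{proposition}

The total size of the $P_i$ may exceed $N$ by a logarithmic factor. What matters
is that the total number of sockets is linear.

For Theorem~\ref{t:cube} we prove that $\rho(P)\le C\sqrt N$ for all connected
pairs of size at most $N$. We apply Proposition~\ref{p:reduce}, the inductive
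hypothesis, and Proposition~\ref{p:assemble}(i) with $k=O(N^{1/18})$. This gives
\[
\rho(P)\le c\bigl(CN^{17/36}\sqrt{\log N}+\sqrt N\bigr),
\]
where $c$ does not depend on $C$. If $C\ge2c$ and $N$ exceeds an absolute
constant $N_0$, the right-hand side is at most $C\sqrt N$. There are only
finitely many pairs of size at most $N_0$, and we take $C$ large enough for them.

For Theorem~\ref{t:fill} we put $\varphi(N)=\exp(b(\ln\ln N)^2)$, where $b\ge1$,
and prove that $\tau(P)\le N\varphi(N)$ for $N\ge16$. For $N>N_0$ the $P_i$ have
size at most $N^{6/7}$, and so $S=O(N\ln N\,\varphi(N^{6/7}))$ and
$\log S=O(b\ln N)$. Thus $\tau(P)=O(bN\ln^2\!N\,\varphi(N^{6/7}))$. Since
$\varphi(N)/\varphi(N^{6/7})\ge(\ln N)^{b\ln(7/6)}$, a large $b$ settles both
the inductive step and the cases $N\le N_0$.

Consequently, $M$ is presented by an even link that is a subcomplex of a
triangulated $S^3$ with $O(n\varphi(n))$ tetrahedra. We cone this $S^3$ to get a
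$4$-ball. After a bounded subdivision, the core of each annulus has a simplicial
regular neighborhood $U$, and the annulus meets $\partial U$ in two framing
curves. We cone these curves, and then the two resulting $2$-spheres. This
completes $U$ to a $3$-sphere, and the cone over it is the required $2$-handle.
The number of simplices grows only by a constant factor, and
Theorem~\ref{t:fill} follows. The steps of the whole argument are listed in
Table~\ref{tab}.

\begin{table}
\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\begin{enumerate}
\item Reduce the vertex degrees, and color the vertices at random with about
$N^{1/6}$ colors. Cancel the points where four colors meet in pairs, by adding
tubes (Sections~\ref{s:degree} and~\ref{s:color}).
\item Correct the spin invariants of the curves where three colors meet and of
the walls where two colors meet. Remove these curves by surgery
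(Sections~\ref{s:parity} and~\ref{s:finish}).
\item Cut along the walls, and close up the pieces with small handlebodies. One
additional piece, a thickened graph in $S^3$, serves to undo all of the tubes
(Section~\ref{s:cut}).
\item Present the pieces by induction, arrange the presentations in a cubic
array, and connect their sockets by wires (Section~\ref{s:assemble}).
\end{enumerate}
\end{minipage}}
\end{center}
\caption{The steps of the construction.}\label{tab}
\end{table}

\heading{Sharpness. }
The lower bounds rest on two known results. Every closed orientable hyperbolic
$3$-manifold has an infinite sequence of distinct finite covers whose first
Laplace eigenvalues are bounded away from zero (Long, Lubotzky, and Reid
\cite{LLR}). For such a sequence $(M_i)$ there is a $c>0$ such that every
rational surgery diagram of $M_i$ has at least $c\,\mathrm{vol}(M_i)^2$
crossings (Lackenby \cite[Theorem~1.10]{Lac}).

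\begin{proof}[Proof of Corollary~\ref{c:sharp}]
The boundary curves of a cubical framed link in $[0,r]^3$ have $O(r^3)$ edges.
In a generic, almost vertical projection each edge crosses $O(r)$ others. So
there are $O(r^4)$ crossings, and this also bounds the sum of the absolute
values of the framings. Adding $O(r^4)$ kinks makes the framing the blackboard
one. Theorem~\ref{t:cube} now gives the upper bounds.

The covers $M_i$ inherit triangulations with $n=O(\mathrm{vol}(M_i))$
tetrahedra, and so they require $\Omega(n^2)$ crossings. Hence (iii) is tight,
and so is (i) by the previous paragraph. For (ii) we use the argument of Buck
and Simon \cite{BS}. Two lattice edges at distance $d$ cross in a random
projection with probability $O((1+d)^{-2})$. For a link with $\ell$ edges, these
probabilities sum to $O(\ell^{1/3})$ for each fixed edge. Thus the link has a
diagram with $O(\ell^{4/3})$ crossings, and $\ell=\Omega(n^{3/2})$.
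\end{proof}

\heading{Related work. }
The conversion in the opposite direction, from a blackboard-framed diagram to a
triangulation, has linear cost; see Cha \cite{Cha18}. Chambers, Dotterrer,
Manin, and Weinberger \cite{CDMW} proved that a null-cobordant manifold of
bounded geometry and volume $V$ has a null-cobordism of volume
$O(V^{1+\varepsilon})$. They treat oriented and unoriented cobordism, but their
method may well adapt to the spin case, and so we regard Theorem~\ref{t:fill} as
secondary. In Theorem~\ref{t:cube} there is no room for a factor
$n^\varepsilon$, or even for a logarithm. We know of no earlier statement of the
bounds (i) and (ii) of Corollary~\ref{c:sharp}, with or without spin structures,
nor of the bound (iii) for even links.

Several of our tools have well-known sources. The removal of strata in
Section~\ref{s:reduce} is the geometric form of the Atiyah--Hirzebruch spectral
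sequence, applied to a map into a simplex; for oriented $3$-manifolds this
procedure was made quantitative by Cha \cite{Cha16}. Choosing the map at random
on the vertices is in the spirit of Gromov and Guth \cite{GG}. The routing of
wires comes from \cite{KB} and from three-stage switching networks \cite{Ben}.

\heading{Further work. }
We do not settle whether $O(n)$ simplices suffice in Theorem~\ref{t:fill}. Even
without spin structures, this is the main question left open in \cite{CT}. Our
recursion has about $\log\log n$ levels and loses logarithmic factors at each of
them. Nor do we know whether the link in Corollary~\ref{c:sharp} can be a
polygonal link with $O(n)$ edges.

\section{Assembling Presentations}\label{s:assemble}

This section contains the definitions and the proof of
Proposition~\ref{p:assemble}.

We first fix a convention. A bounded number of barycentric subdivisions
multiplies the size of every subcomplex by a constant, and we perform such
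subdivisions without notice, in particular before gluing triangulated pieces. At
this cost, regular neighborhoods of subcomplexes become subcomplexes. Also,
disjoint paths in the $1$-skeleton can be thickened to disjoint simplicial bands
with prescribed end edges. Indeed, in the small star of each successive vertex
of a path we cone an arc of the link that joins the two directions of the path
and starts where the previous piece of the band ended.

\subsection{Spin Structures and Pairs}\label{s:pairs}

For an annulus $A$ in a spin $3$-manifold, let $q(A)\in\Z/2$ be $0$ if the core
of $A$, with the normal framing given by $A$, inherits the bounding spin
structure, and $1$ otherwise. We need the following standard facts; see
\cite{Joh}, \cite[Chapter~IV]{Kir}, and \cite[Sections~5.6 and~5.7]{GS}.

\begin{enumerate}
\item[(S1)] A full twist changes $q(A)$, and in $S^3$ the value $q(A)$ is the
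parity of the framing. The spin structure on the exterior of $A$ extends over
the surgery along $A$ if and only if $q(A)=0$, and then it extends uniquely.
\item[(S2)] Let $F$ be a compact orientable surface in a spin $3$-manifold.
Evaluating $q$ on neighborhoods of simple closed curves defines a function on
$H_1(F;\Z/2)$ with $q(x+y)=q(x)+q(y)+x\cdot y$. In particular, the values of $q$
on the components of $\partial F$ sum to $0$. A spin structure extends, and then
uniquely, over a $3$-dimensional $2$-handle exactly when $q=0$ on the attaching
curve.
\item[(S3)] For closed $F$, the Arf invariant of $q$ is additive under disjoint
union and connected sum, and it is unchanged by compression along a curve with
$q=0$. It vanishes on the boundary of a compact spin $3$-manifold. If $F$ is
connected of genus $g$ and the Arf invariant vanishes, then some $g$ disjoint
curves with $q=0$ cut $F$ into a connected planar surface.
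\end{enumerate}

A \emph{ribbon} is a compact surface $R$ without closed components; it may be
empty, disconnected, or nonorientable. A \emph{socket} is a disc $D\subseteq R$
that meets the closure of $R\setminus D$ in at most three disjoint
\emph{attaching arcs} of $\partial D$. It comes with one more arc of
$\partial D$, disjoint from these, which we call its \emph{tab}.

A \emph{pair} $P=(M,R)$ consists of a closed spin $3$-manifold $M$ and a ribbon
$R\subset M$ with a set of disjoint sockets. It is \emph{connected} if $M$ is.
Its \emph{size} is the least number of tetrahedra in a triangulation of $M$ in
which $R$, the sockets, and the tabs are subcomplexes. We use two operations on
pairs.

\begin{itemize}
\item \emph{Sum.} Let $h\colon D\to D'$ be a homeomorphism of two sockets that
matches their attaching arcs and their tabs. Cutting $M$ along $D$ and $D'$
creates two boundary spheres. We glue them by the orientation-reversing
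homeomorphism that covers $h$. The new ribbon is the closure of
$R\setminus(D\cup D')$, glued along the attaching arcs. The new spin structure
is any one that restricts to the old one on the cut manifold. There is one such
structure if $D$ and $D'$ lie in different components of $M$, and there are two
otherwise.
\item \emph{Surgery.} Let $A$ be an annular component of $R$ with no sockets and
with $q(A)=0$. We remove $A$ from $R$, perform surgery along it, and extend the
spin structure.
\end{itemize}

A pair is \emph{assembled} from given pairs if it arises from their disjoint
union by a sequence of sums followed by a sequence of surgeries. This relation
is transitive, since a sum that follows a surgery can be performed before it.
Indeed, the two operations have disjoint supports, and the spin structure
extends back over the old solid torus because its meridian still has $q=0$.

A \emph{presentation} of a connected pair $P$ in a ball $Q\subset S^3$ consists
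of an even link $L$ and a ribbon $R$ with sockets, disjoint from each other and
lying in the interior of $Q$, such that surgery along $L$ turns $(S^3,R)$
into~$P$. In addition, every socket has a \emph{lead}, which is a band from its
tab to $\partial Q$. The leads are pairwise disjoint, and they meet
$L\cup R\cup\partial Q$ only in their ends.

We let $\tau(P)$ be the least number of tetrahedra in a triangulated ball $Q$
carrying a presentation of $P$ in which all of these objects are subcomplexes.
We let $\rho(P)$ be the least positive integer $r$ for which there is a cubical
presentation in $Q=[0,r]^3$ with all leads ending in the top face. Both numbers
are finite. Indeed, $M$ is presented by an even link \cite{Kap}, and a ribbon,
being a thickened graph, can be moved off the surgery tori and does not separate
the exterior.

\subsection{Connecting Sockets by Wires}

The next lemma says that sums can be carried out along bands routed in any way
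we like.

\begin{lemma}\label{l:wire}
Let a connected pair $P$ be assembled from connected pairs that are presented in
disjoint balls $Q_i$ inside a ball $Q$. Suppose that their leads are extended by
disjoint bands, called \emph{wires}, that run outside the $Q_i$. The wires join
the leads of the sockets to be summed, and they take the other leads to
$\partial Q$. Then we obtain a presentation of $P$ in $Q$ as follows.
\begin{enumerate}
\item[\rm(a)] Add at most three half twists to each wire.
\item[\rm(b)] Encircle some of the wires by small $0$-framed unknots, and add
these to $L$.
\item[\rm(c)] For each sum, consider the disc formed by the two sockets, their
leads, and the wire. Replace it by at most three disjoint strips inside it that
join the corresponding attaching arcs.
\item[\rm(d)] Move some annular components from $R$ to $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a sum of sockets $D$ and $D'$, let $\beta$ be the band formed by their leads
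and the wire. After at most one half twist, $\beta$ identifies the two tabs in
the same direction as $h$ does. Then the disc $D\cup\beta\cup D'$ has a ball
neighborhood in which it is flat and in which $h$ is, up to isotopy, the
reflection in a plane across the middle of $\beta$.

Since $P$ is connected, some of the wires join the $Q_i$ into a tree. We perform
their sums first. Such a sum is a connected sum of two different manifolds. In
each of them, the ball to be deleted can be taken to be a neighborhood of the
socket, its lead, and the outside of $Q_i$. Thus (c) gives a presentation of the
sum in the union of the two balls with a neighborhood of the wire. This union is
again a ball, and the other wires run outside it, so we can continue.

Every remaining sum takes place in a connected manifold, where it removes two
balls and identifies their boundaries by a reflection. By the usual dotted
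circle notation \cite[Section~5.4]{GS}, this is the same as running the strips
of (c) along $\beta$ and performing $0$-surgery on a small circle around them.
This surgery selects one of the two admissible spin structures; we call it
$s_\beta$.

We claim that a full twist in $\beta$ selects the other one. In the summed
manifold, $\beta$ closes up to an annulus. The value of $q$ on this annulus with
respect to $s_\beta$ is determined by the local model above, and so it is the
same for all $\beta$. A full twist changes $q$ with respect to any fixed spin
structure, and hence it must change $s_\beta$. Thus (a) suffices to obtain the
prescribed spin structure.

Finally, the annuli along which surgeries are to be performed have $q=0$. On the
exterior of $L$ the spin structure is that of $S^3$. So these annuli have even
framings, and we can move them to~$L$.
\end{proof}

If the disc in (c) is simplicial or cubical, then so are the strips after a
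bounded subdivision. We can take the outer strips to be thin neighborhoods of
the two sides of the disc, and the middle strip to be what remains after
deleting slightly thicker neighborhoods.

\subsection{Routing the Wires}

We need one routing lemma for $\rho$ and one for $\tau$. The first is classical.

\begin{lemma}\label{l:switch}
Let $\pi$ be a permutation of $\{1,\dots,s\}^2$. There are disjoint paths in the
lattice $\frac13\Z^3$ that join $(x,0)$ to $(\pi(x),3s+3)$ for all $x$ and lie
in $[1,s+1)^2\times[0,3s+3]$.
\end{lemma}

\begin{proof}
We form a bipartite multigraph with an edge from the row of $x$ to the row of
$\pi(x)$ for every $x$. It is $s$-regular, so it splits into $s$ perfect
matchings. We move each point within its row to the column numbered by its
matching, then within that column to its target row, and then within that row to
its target.

Each of the three stages needs height $s+1$. In a row with $y$-coordinate $y_0$,
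the $j$th path rises to height $j$ and steps to the plane $y=y_0+\frac13$. There
it runs to its new $x$-coordinate. It then steps to $y=y_0+\frac23$, rises to
height $s+1$, and returns to $y=y_0$. Columns are treated symmetrically.
\end{proof}

We call this arrangement a \emph{switchboard} of side $s$. The second lemma uses
triangulations of a surface with a fixed set of labeled vertices, in which loops
and multiple edges are allowed.

\begin{theorem}[Disarlo and Parlier {\cite[Theorem~1.4]{DP}}]\label{t:DP}
Up to a homeomorphism fixing the vertices, any two triangulations of a closed
orientable surface of genus $g$ with $v$ labeled vertices are related by
$O(g\log(g+1)+v\log(v+1))$ flips.
\end{theorem}

\begin{lemma}\label{l:product}
Let $F$ and $F'$ be closed connected orientable surfaces of the same genus, each
triangulated with at most $s$ triangles. Let $A\subset F$ and $A'\subset F'$ be
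systems of equally many disjoint, numbered, simplicial arcs. Then
$(F\times I,A\times I)$ has a triangulation with $O(s\log s)$ tetrahedra whose
two ends are isomorphic to $(F,A)$ and $(F',A')$, up to bounded subdivision and
respecting the numbering.
\end{lemma}

\begin{proof}
Stacking a tetrahedron on a triangle adds a vertex, so at a cost of $O(s)$
tetrahedra we may assume that $F$ and $F'$ have equally many vertices. We select
an endpoint of each arc, and we label the vertices so that the selected ones
correspond.

We start with two layers of prisms over $F$. For each flip given by
Theorem~\ref{t:DP}, we lay a tetrahedron on the two triangles being flipped. We
finish with two layers of prisms over $F'$. The result is $F\times I$, it
becomes simplicial after two barycentric subdivisions, and the vertical segment
through each vertex lies in the $1$-skeleton.

In the two outermost layers we take the vertical strips over the arcs. We
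connect them by thickening the vertical segments through the selected vertices.
The resulting bands are isotopic to thin bands along vertical segments. Their
twisting is absorbed by rotating the product structure near these segments.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:assemble}]
(i) We first lay out the center lines of the wires. Each starts at a lattice
point at the end of its lead. Let $s=r+1+\lceil\sqrt{kp}\rceil$. We divide the
cubes presenting the $P_i$ into at most $k^2$ groups of at most $k$ cubes, and
from each group we build a tower over a square of side $2s$.

The cubes of a tower are placed one above another over one quarter of the
square. The space over another quarter serves as a shaft, in which wires run
vertically. Above each cube we put a switchboard of side $2s$ that moves the
wires of this cube, together with those arriving in the shaft, to distinct
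vertical lines of the shaft. There is room for them, since $kp\le s^2$. The
tower has height $O(ks)$.

We place the towers in a $k\times k$ array, with the cube of $Z$ beside them.
Above everything we put one more switchboard, of side $O(ks+\rho(Z))$. It brings
the wires to be joined to adjacent positions, where we join them. The other
wires continue to the top. The whole arrangement fits in a cube of side
$O(ks+\rho(Z))$.

The center lines are disjoint paths in $\frac13\Z^3$. Thickening them to bands,
inserting at most three half twists, and adding the small unknots require only
finitely many local models. Hence, after scaling by an absolute constant, the
presentation given by Lemma~\ref{l:wire} is cubical.

(ii) We join the triangulated balls by small $1$-handles into one ball. Its
boundary sphere has $O(S)$ triangles and carries the ends of the leads. We also
take a shell $S^2\times I$ with $O(S)$ tetrahedra that contains, side by side, a
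U-shaped band for each sum and a vertical band for each remaining socket. We
connect the ball to the inner boundary of the shell using
Lemma~\ref{l:product}, and we apply Lemma~\ref{l:wire}. The twists and the
unknots are added inside the shell, at a bounded cost for each.
\end{proof}

A \emph{network} is a connected ribbon that consists only of sockets and of
bands joining their attaching arcs. Thus it is a thickened graph of maximum
degree at most three.

\begin{lemma}\label{l:network}
A network $T$ with at most $u$ sockets, $u\ge2$, has an embedding in $S^3$ with
$\rho(S^3,T)=O(\sqrt u)$, and an embedding with $\tau(S^3,T)=O(u\log u)$. Both
bounds remain valid if at most one full twist is added to each band.
\end{lemma}

\begin{proof}
We place the sockets in a flat square array with constant spacing, with their
leads and the initial pieces of their bands pointing upward. We complete the
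bands by one switchboard, or by Lemma~\ref{l:product} and a shell as above. At
most one half twist per band makes the resulting surface homeomorphic to~$T$.
\end{proof}

\section{Cutting Along Surfaces}\label{s:cut}

Here we show that cutting a pair along a surface can be reversed by sums and
surgeries, and we bound the cost of closing up the pieces.

\subsection{Caps}

Let $F$ be a closed connected orientable surface with a system $A$ of disjoint
arcs. A \emph{cap} for $(F,A)$ is a handlebody $V$ with $\partial V=F$,
decomposed into $0$-handles and $1$-handles, together with a ribbon in $V$ that
meets $F$ in $A$. In each $0$-handle, the ribbon consists of one flat socket
with at most three radial bands leading to the boundary of the handle. In each
$1$-handle $D^2\times I$, it is a product band $J\times I$, where $J$ is an arc
in the interior of $D^2$. If $F$ lies in a spin $3$-manifold, we call the cap
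\emph{admissible} if $q=0$ on the meridians of all $1$-handles. By (S2), the
spin structure then extends uniquely over $V$.

\begin{lemma}\label{l:cut}
Let $(M,R)$ be a pair. Let $F\subset M$ be a closed orientable surface that
avoids the sockets and crosses $R$ transversally in arcs, and let an admissible
cap be given for each component of $F$. Cut $M$ along $F$, and attach a copy of
each cap on either side. Then $(M,R)$ is assembled from the components of the
resulting pair.
\end{lemma}

\begin{proof}
We sum each socket of a cap with its twin in the other copy, using the identity
map. This amounts to deleting the two copies of each $0$-handle and gluing their
boundaries. Thus the two copies of $F$ are reglued everywhere except along the
sides $S^1\times I$ of the $1$-handles, and the pieces of $R$ are reconnected.

The two copies of a $1$-handle now form a solid torus, whose boundary consists
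of the two copies of $S^1\times I$. The two product bands form an annulus in it,
with the framing curve given by the two copies of $\{\mathrm{pt}\}\times I$.
Surgery along this annulus identifies the two copies of $S^1\times I$. So these
surgeries recover $(M,R)$.

It remains to check the spin structures. The given structure on $M$ restricts to
the exterior of the solid tori, and it extends over the original solid tori
because their meridians have $q=0$. By the uniqueness in (S2), this extension
restricts to the spin structure of the capped manifold. Hence it is a permitted
choice for the sums, and the surgeries lead from it to the given structure on
$M$.
\end{proof}

\begin{lemma}\label{l:cap}
Let $F$ be a closed connected orientable surface in a spin $3$-manifold, with
Arf invariant $0$. Suppose that $F$ is triangulated with $s$ triangles and that
$A$ is a system of disjoint simplicial arcs. Then $(F,A)$ has an admissible cap
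with $O(s)$ sockets, triangulated compatibly with $O(s\log s)$ tetrahedra.
\end{lemma}

\begin{proof}
The genus $g$ of $F$ and the number $t$ of arcs are $O(s)$. Let $F'$ be the
boundary of a long box, with $g$ copies of a fixed one-holed torus attached in a
row and with $t$ arcs beside them. It has $O(s)$ triangles. We connect $F$ to
$F'$ by Lemma~\ref{l:product}, and we transport $q$ to $F'$.

In each torus of Arf invariant $0$ we choose a nonseparating curve with $q=0$
from a fixed list of three. The number of the other tori is even. We group them
into consecutive couples, and we join the two tori of each couple by a band
running along the row. These bands can be chosen disjoint from one another and
from the arcs. A couple with its band is a one-holed surface of genus $2$ with
Arf invariant $0$. By (S3) it is cut into a connected planar surface by two
disjoint curves with $q=0$. There are only finitely many quadratic forms on this
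surface, so the curves can be taken from a fixed finite list. All of the $g$
chosen curves are then simplicial after a bounded subdivision.

We attach $2$-handles along these curves, triangulating them by coning, and we
thicken their cocores to bands. The new boundary is a sphere with $O(s)$
triangles and $t+2g$ arcs. We take a ball with $O(s)$ tetrahedra that contains a
flat thickened tree of maximum degree at most three, with $O(s)$ sockets and
with $t+2g$ bands ending on the boundary. We connect it to our sphere by a
second application of Lemma~\ref{l:product}.

Read from the ball outward, and ignoring the two collars, the result is the ball
with $g$ one-handles attached, and it is a cap. The spin structure extends over
it by (S2). So every curve bounding a disc in it has $q=0$, and the cap is
admissible.
\end{proof}

\subsection{Undoing Tubes}

To \emph{add a tube} to a pair means to remove two disjoint balls that avoid the
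ribbon, glue their boundary spheres by an orientation-reversing homeomorphism,
and extend the spin structure in any way. The next lemma removes any number of
tubes at once.

\begin{lemma}\label{l:tubes}
Let $(M_1,R)$ arise from a connected pair $(M_0,R)$ by adding tubes. Let
$T\subset M_1\setminus R$ be a network that crosses the sphere of each tube
once, in a band, and whose graph becomes a tree when it is cut at these
crossings. Then every embedding of $T$ in $S^3$ can be modified, by at most one
full twist in each band, so that $(M_0,R)$ is assembled from $(M_1,R\cup T)$ and
$(S^3,T)$.
\end{lemma}

\begin{proof}
Let $V$ be a regular neighborhood of $T$, and let $X$ be the closure of
$M_1\setminus V$. The spheres of the tubes meet $X$ in discs. Cutting $X$ along
these discs gives $M_0$ with one ball removed, namely the union of the deleted
balls with a neighborhood of the tree. So $X$ is the connected sum of $(M_0,R)$
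with a handlebody. The discs form a complete system of meridian discs for this
handlebody, and their boundaries also bound a complete system of meridian discs
in $V$. Therefore $X\cong M_0\#(-V)$ by a homeomorphism that is the identity on
the boundary. The spin structure of $M_1$ induces the original one on the
summand $M_0$, and some spin structure $s$ on $-V$.

The manifold $V$ is the orientable $I$-bundle over $T$, and reflecting the
fibers reverses its orientation. Hence the given embedding of $T$ extends to an
orientation-preserving embedding of $-V$ in $S^3$. A full twist in a band
changes the induced spin structure by the class dual to the meridian disc of
that band. These classes span $H^1(V;\Z/2)$, so we can arrange that the induced
structure is $s$.

Let $X'$ be the exterior of this embedding. Then $X\cup X'=M_0\#S^3=M_0$ as spin
manifolds, compatibly with the spin structures on $X$ and $X'$. We apply
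Lemma~\ref{l:cut} to the surface $\partial X$ and the cap $(V,T)$. The two
resulting pairs are $(M_1,R\cup T)$ and $(S^3,T)$.
\end{proof}

\section{Reducing the Size to \boldmath$O(N^{5/6}\log N)$}\label{s:reduce}

We now turn to Proposition~\ref{p:reduce}. Let $(M,R)$ be a connected pair of
size at most $N$, and let $K=\lfloor N^{1/6}\rfloor$.

\subsection{Reducing the Degrees}\label{s:degree}

The \emph{degree} of a vertex is the number of tetrahedra containing it. A
random coloring is well distributed only if no vertex has a very large degree.

\begin{lemma}\label{l:degree}
The pair $(M,R)$ has a triangulation with $O(N)$ tetrahedra in which all degrees
are $O(\sqrt N)$.
\end{lemma}

\begin{proof}
We use decompositions into polyhedra whose faces are identified in pairs, and we
count incidences with multiplicity. Two barycentric subdivisions make such a
decomposition simplicial. It suffices to find one with $O(N)$ flags in which
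every cell belongs to $O(\sqrt N)$ flags.

We cut the cell decomposition dual to the given triangulation along $R$, and we
subdivide the pieces of $R$ along the attaching arcs and at the ends of the
tabs. The ribbon meets a dual $3$-cell, if at all, in the cone over a circle or
over an arc. So the pieces of the dual cells are again cells. There are $O(N)$
flags, and every vertex belongs to boundedly many of them. We triangulate each
$2$-cell by a zigzag, which adds at most two diagonals at each corner. Now every
$3$-cell is a ball whose boundary $\Sigma$ is triangulated with bounded degrees.

Let $\Sigma$ have $d$ triangles, where we may assume that $d$ is large. By
cutting a spanning tree of the dual graph of $\Sigma$, we partition the
triangles into $O(\sqrt d)$ subtrees, at least two, of size $O(\sqrt d)$ each.
The edges not crossed by these subtrees form a connected graph with $O(\sqrt d)$
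faces. We repeatedly delete its leaves and then suppress its vertices of degree
two, keeping one if only a cycle remains. By Euler's formula, the resulting
graph $G$ has $O(\sqrt d)$ vertices and edges.

We divide the ball into a collar $\Sigma\times I$ and an inner ball, and we cut
the collar into prisms over the faces of $G$. The fine triangulation is retained
only on the outer boundary. This gives $O(\sqrt d)$ three-cells with
$O(\sqrt d)$ flags each. After this is done in all of the balls, every cell is
incident to boundedly many $3$-cells, and the lemma follows.
\end{proof}

After a further bounded subdivision, $R$ has a spine $\Gamma$ in the
$1$-skeleton that meets each socket in a star centered at a vertex. By an
isotopy we replace $R$ with a thin neighborhood of $\Gamma$ in $R$, and each
socket with a small disc around the center of its star. We keep the present
triangulation; the new ribbon is simplicial in a bounded subdivision of it.

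\subsection{Coloring the Vertices}\label{s:color}

Suppose that the vertices are colored with colors from $\{0,1,\dots,K\}$. A
tetrahedron is \emph{rainbow} if its vertices have four distinct colors. Its
\emph{sign} compares the increasing order of the colors with the orientation of
$M$.

\begin{lemma}\label{l:color}
After stellar subdivision of some of the tetrahedra, there is a coloring in
which every color appears in $O(N^{5/6})$ tetrahedra, and the rainbow tetrahedra
can be matched so that partners have the same colors and opposite signs.
\end{lemma}

\begin{proof}
We color the vertices independently and uniformly with $1,\dots,K$. The sum of
the degrees of the vertices of a given color has expectation $O(N/K)$ and, by
Lemma~\ref{l:degree}, variance $O(N^{3/2}/K)$. By Chebyshev's inequality, the
probability that one of these $K$ sums exceeds its expectation by more than
$N/K$ is $O(K^2/\sqrt N)=o(1)$.

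For a set $U$ of four colors, let $\varepsilon_U(\sigma)$ be the sign of the
tetrahedron $\sigma$ if its set of colors is $U$, and $0$ otherwise. Let
$z_U=\sum_\sigma\varepsilon_U(\sigma)$. If $\sigma$ has two vertices outside
$\sigma'$, then exchanging their colors shows that
$\varepsilon_U(\sigma)\varepsilon_U(\sigma')$ has expectation $0$. For each
$\sigma$, this covers all but five tetrahedra $\sigma'$. Hence $\sum_Uz_U^2$ has
expectation $O(N)$. By the inequalities of Markov and Cauchy--Schwarz, with
probability at least $\frac12$ we have
\[
\sum_U|z_U|=O(K^2\sqrt N)=O(N^{5/6}).
\]
We fix a coloring for which this bound and all of the degree bounds hold.

We match as many rainbow tetrahedra as possible, which leaves $\sum_U|z_U|$ of
them. We subdivide each of these at a new vertex of color $0$. The $z_U$ are the
coefficients of a $3$-chain $z$ in the simplex whose vertices are the colors.
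This chain is the image of the fundamental cycle of $M$, and so $\partial z=0$.
The new tetrahedra contribute the cone over $\partial z$ with apex $0$, which is
zero. Thus they can be matched as well.
\end{proof}

The \emph{region} of color $i$ is the union of the dual $3$-cells of the
vertices of color $i$. Two regions meet in an orientable surface, called a
\emph{wall}. Three regions meet in \emph{triple curves}, and four regions meet
exactly at the barycenters of the rainbow tetrahedra. The ribbon avoids the
triple curves and crosses the walls transversally in arcs, and the sockets avoid
the walls.

For every two matched tetrahedra we add a tube at their barycenters, gluing so
that the colors agree. This gluing reverses orientation because the signs are
opposite. Now no four regions meet. Every triple curve is a circle, and its
neighborhood is the product of the circle with a disc divided into three
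sectors.

\subsection{Correcting the Spin Invariants}\label{s:parity}

Each triple circle is framed by any of the three walls at it, and so $q$ is
defined on it. We want to perform surgery along the triple circles and then
apply Lemma~\ref{l:cap} to the walls. The first step requires $q=0$, and the
second requires Arf invariant $0$. We achieve both by taking connected sums with
two kinds of colored manifolds, which we call \emph{gadgets}. Each connected sum
is taken inside regions of the same color.

\heading{Triple circles. }
Let $e_{ijk}\in\Z/2$ be the sum of $q$ over all triple circles with colors
$i,j,k$. Applying (S2) to the wall between the colors $i$ and $j$, we get
\begin{equation}\label{e:circles}
\sum_{k\ne i,j}e_{ijk}=0.
\end{equation}
The first gadget is $S^3$. We color the four faces of the boundary of a
tetrahedron with $i,j,k,0$, and we pull this coloring back by the Hopf map.
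There are four triple circles, each with framing $\pm1$, and so each has $q=1$.

We add one such gadget for every triple of nonzero colors with $e_{ijk}=1$.
After that, $e_{ijk}=0$ for all triples of nonzero colors. Since
\eqref{e:circles} still holds, $e_{ij0}=0$ as well.

Next, for every triple of colors we join all of its circles into one by
color-preserving tubes. Such tubes exist because the local model at a point of a
triple circle has a color-preserving reflection. In each adjacent wall, a tube
joins two boundary circles by a band. By (S2), the values of $q$ add up. Hence
all triple circles now have $q=0$.

\heading{Walls. }
Since $q$ vanishes on the boundary circles of each wall, it descends to the
closed surface obtained by filling these circles with discs. Let $a_{ij}$ be the
Arf invariant of this surface for the wall between the colors $i$ and $j$. We
compress the boundary of region $i$ along its triple circles and apply (S3),
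which gives
\begin{equation}\label{e:walls}
\sum_{j\ne i}a_{ij}=0.
\end{equation}
The second gadget is $T^2\times S^1$, with a spin structure for which
$T^2\times\{\mathrm{pt}\}$ has Arf invariant $1$. We color it by dividing $S^1$
into three arcs of colors $i,j,0$. We also equip it with a fixed ribbon of
annuli with $q=0$, transversal to the walls, such that surgery along them gives
$S^3$. The annuli dual to any even link presenting this spin manifold will do.

We add one such gadget for every two nonzero colors with $a_{ij}=1$. This
creates no triple circles. Afterwards $a_{ij}=0$ for nonzero $i,j$, and then
$a_{i0}=0$ by \eqref{e:walls}. Finally, we make every nonempty wall connected by
tubes at its interior points, and then we do the same for every nonempty region.
This changes neither the triple circles nor the $a_{ij}$.

\subsection{Splitting the Manifold}\label{s:finish}

Let $(M_0,R_0)$ be the connected sum of $(M,R)$ with all of the gadgets, and let
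$(M_1,R_0)$ be the colored pair we have constructed, which is $(M_0,R_0)$ with
tubes added. We call a triangulation of a colored pair \emph{balanced} if the
regions, the ribbon, the sockets, and the tabs are subcomplexes and every region
has $O(N^{5/6})$ tetrahedra.

\begin{proof}[Proof of Proposition~\ref{p:reduce}]
We first check that $(M_1,R_0)$ has a balanced triangulation in which the
spheres of the tubes are subcomplexes. There are $O(K^3)=O(\sqrt N)$ gadgets,
each of bounded size, and we attach those destined for the same region one after
another in a chain. Whenever we join components by tubes, we also join them in a
chain, so that each component receives at most two ends of tubes. A tetrahedron
or a gadget meets boundedly many components. So it contains boundedly many of
the removed balls, and it can be subdivided into boundedly many tetrahedra.
Balance now follows from Lemma~\ref{l:color}.

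Next, we construct a network for Lemma~\ref{l:tubes}. The ribbon $R_0$ does not
separate $M_0$. So the dual graph of the triangulation remains connected after
we delete the edges that cross $R_0$ or the spheres. We take a spanning tree of
this graph, and we add one edge through each sphere. We split the vertices of
degree four and thicken the result to a network $T$. It has bounded complexity
in each tetrahedron, avoids the triple circles, and crosses the walls
transversally in arcs. Thus $(M_1,R_0\cup T)$ still has a balanced
triangulation.

Now we perform surgery along all triple circles, which is possible since they
have $q=0$. We remove a regular neighborhood of each circle. The walls cut its
boundary torus into three annuli. We cone each of the three cutting circles to a
disc, which we add to the adjacent wall. Then we cone each of the three
resulting spheres to a ball, which we add to the adjacent region.

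Let $\mu$ be a simplicial meridian of the removed solid torus that crosses each
cutting circle once. In the boundary of each new ball, an arc of $\mu$ and two
radii form a path between the centers of the two discs. The cones over these
three paths form an annulus between $\mu$ and the core of the new solid torus.
Surgery along this annulus reverses the surgery just performed, including the
spin structure. We add all of these annuli to the ribbon and call the resulting
pair $(M_2,R_2)$. Its triangulation is balanced, since coning increases the size
of each region only by a constant factor.

In $M_2$ the walls are disjoint closed connected surfaces of Arf invariant $0$,
and the regions are connected. We choose a cap for each wall by
Lemma~\ref{l:cap}. Let $P_1,\dots,P_m$ be the nonempty regions with their caps
attached; we have $m\le K+1$. The walls of one region have $O(N^{5/6})$
triangles in total. Therefore each $P_i$ has size $O(N^{5/6}\log N)$. It has
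$O(N^{5/6})$ sockets, counting both those in the region and those in the caps.

By Lemma~\ref{l:cut}, $(M_2,R_2)$ is assembled from the $P_i$. Surgery along the
added annuli turns it into $(M_1,R_0\cup T)$. The network $T$ has $O(N)$
sockets. We embed it in $S^3$ by either part of Lemma~\ref{l:network}, twist its
bands as Lemma~\ref{l:tubes} requires, and set $Z=(S^3,T)$. Then $(M_0,R_0)$ is
assembled from $(M_1,R_0\cup T)$ and $Z$. Finally, surgery along the annuli in
the gadgets turns $(M_0,R_0)$ into $(M,R)$. By transitivity, $(M,R)$ is
assembled from $Z,P_1,\dots,P_m$.
\end{proof}

\end{document}
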